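\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Kc}{K^{\mathrm{conn}}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\g}{\mathfrak{g}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\title[Computing the $\ell$-adic monodromy group]{Computing the $\ell$-adic monodromy group of an abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

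\begin{document}

\begin{abstract}
We give an algorithm that takes an abelian variety over a number field and a
prime $\ell$, and determines the image of the Galois group on the $\ell$-adic
Tate module together with its Zariski closure. No conjecture is assumed. It
follows that the Sato--Tate group, and the number of independent Tate classes on
any power of the variety, are computable. For the cohomology of an arbitrary
smooth projective variety we compute the component group and a maximal torus of
the monodromy group.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an abelian variety of dimension $g$ over a number field $K$, and let
$\ell$ be a prime. The Galois action on the Tate module of $A$ is a
representation $\rho:\Gal(\overline K/K)\to\GL(2g,\Z_\ell)$. The Zariski closure
$G$ of its image is called the {\em $\ell$-adic monodromy group} of $A$. It is
reductive (\cite{faltings}), and the image of $\rho$ is open in $G(\Q_\ell)$
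(\cite{bogomolov}). The Tate classes on the powers of $A$ and the Sato--Tate
group of $A$ are defined in terms of $G$. The fixed field of
$\rho^{-1}(G^\circ)$, where $G^\circ$ is the identity component, is denoted $\Kc$.
Our problem is to compute $G$ from equations for $A$ and its group law.

Several parts of this problem have been solved. The geometric endomorphism ring
can be computed (\cite{lombardo,cmsv}), and for $g\le3$ the endomorphisms and the
Galois action on them determine the Sato--Tate group (\cite{fkrs,fks}). From
$g=4$ onwards this is no longer so. The papers \cite{ggl,gl} determine $\Kc$ for
Jacobians with complex multiplication. For general $A$ the closest work is that
of Zywina (\cite{zywina}). Assuming conjectures that include the Mumford--Tate
conjecture, he recovers $G^\circ$ from two well-chosen Frobenius polynomials and
obtains a probabilistic algorithm. Poonen, Testa and van Luijk (\cite{ptvl})
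compute upper bounds for the number of Tate classes on a variety, and use the
Tate conjecture to recognize when a bound is sharp. As far as we know, no
unconditional algorithm has been given for $G$, for $\Kc$, or even for the rank
of $G$.

The word ``compute'' needs some explanation here. The entries of $\rho(\gamma)$
are $\ell$-adic numbers that are only ever known to finite precision. So one can
verify that an element does not satisfy an equation, but not that it does. We
will describe $G$ in two ways. The first is exact: we give equations over $\Qb$
for a group that is conjugate to $G$ over $\Qb_\ell$. The second consists of a
basis of $\Lie(G)$ and a representative of every component. In this description a
matrix over $\Z_\ell$ is given by a program that prints it modulo any requested
power of $\ell$.

We show that both descriptions can be computed for every $A$ and every $\ell$. We
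also find a level at which the image of $\rho$ is determined inside $G(\Q_\ell)$
(Theorem \ref{thm:ab}). A part of the method needs nothing but Frobenius
polynomials. For the cohomology of any smooth projective variety over $K$ it
yields $\Kc$, the component group and a maximal torus, again unconditionally
(Theorem \ref{thm:main}). To obtain the whole group in that generality we need one
more integer, the dimension of the commutant of $G^\circ$. We do not know how to
compute this integer in general. For abelian varieties it is supplied by the
theorem of Faltings.

Our starting point is the algorithm of de Graaf (\cite{degraaf}) for the Zariski
closure of a finitely generated matrix group, which builds on \cite{djk}. It
approaches the identity component from below by closures of cyclic groups, which
it computes from multiplicative relations among eigenvalues. It stops when a
finite test shows that nothing is missing. That algorithm needs exact generators,
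and for a Galois representation we have none. However, the closure of a
semisimple cyclic group depends, up to conjugacy, only on the eigenvalues of its
generator, and for Frobenius elements these are known exactly. So the approach
from below is still available, and it is the stopping test that must be replaced.

The tools for this are classical. We use the Frobenius tori of Serre
(\cite{serre,lp97}), a finiteness argument of Faltings (\cite{faltings}), a
theorem of Vinberg on invariants of tuples of matrices (\cite{vinberg}), and the
fact that a connected reductive group has no proper connected reductive subgroup
with the same rank and commutant (\cite{lp95,wintenberger}). Our contribution is
to combine them into a procedure that terminates with a proof of correctness.

Section \ref{sec:tori} is about tori and characteristic polynomials. In Section
\ref{sec:id} we decide whether all Frobenius polynomials satisfy a given
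identity. In Section \ref{sec:cand} we list the groups that remain possible once
a maximal torus is known, and show how to exclude wrong ones. The main algorithm
is in Section \ref{sec:main}, and Section \ref{sec:ab} applies it to abelian
varieties. We close with some examples.

\section{Frobenius elements, tori and characteristic polynomials}\label{sec:tori}

Write $F=\Qb_\ell$. We fix an embedding $\Qb\subset F$ by choosing, one after the
other, compatible primes above $\ell$ in a chain of number fields with union
$\Qb$. Algebraic groups are identified with their $F$-points, and conjugacy always
refers to $\GL(n,F)$. Reductive groups may be disconnected. For varieties over
$\Qb$ we use the standard algorithms that compute closures of images and
irreducible components, find points, and decide first-order statements. In
particular we can decide whether two algebraic subgroups of $\GL(n,F)$ defined
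over $\Qb$ are conjugate.

Let $S$ be a finite set of primes of $K$ containing those above $\ell$. Let
$\Gamma$ be the Galois group of the maximal extension of $K$ unramified outside
$S$. For a subextension $E$ we write $\Gamma_E$ for the subgroup fixing $E$. By
the Chebotarev theorem the Frobenius elements at the primes $\p\notin S$ are dense
in $\Gamma$.

We call a continuous representation $\rho:\Gamma\to\GL(n,\Z_\ell)$
{\em admissible} if it is semisimple over $\Q_\ell$ and there is an integer $w$
such that the following hold for all $\p\notin S$:
\begin{itemize}
\item The characteristic polynomial $P_\p$ of a Frobenius element at $\p$ lies in
$\Z[x]$.
\item For each root $\alpha$ of $P_\p$ there is an integer $j$, $0\le j\le w$,
such that all complex conjugates of $\alpha$ have absolute value $(N\p)^{j/2}$.
\end{itemize}
Such a representation is {\em given} by $K$, $S$, $\ell$, $n$ and an algorithm for
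the map $\p\mapsto P_\p$. Until Section \ref{sec:ab} we fix one, and let $G$ be the
Zariski closure of $\rho(\Gamma)$. This is a reductive group. We denote its rank
by $r$.

\begin{rmk}\label{rem:var}
Let $X$ be a smooth projective variety over $K$. By \cite{deligne} the
semisimplification of the dual of $H^i(X_{\overline K},\Q_\ell)$ is admissible. A
set $S$ is found by spreading out $X$, and $P_\p$ is the factor of weight $i$ in
the zeta function of the reduction, which is found by counting points.
Semisimplification replaces the monodromy group by its quotient by the unipotent
radical. So it changes neither the component group nor the conjugacy class of a
maximal torus.
\end{rmk}

For $x\in\GL(n,F)$ let $G(x)$ be the Zariski closure of the group generated by
$x$, and let $x=x_sx_u$ be the Jordan decomposition. Then
$G(x)=G(x_s)\times G(x_u)$, and $G(x_u)$ is connected. If
$\alpha_1,\ldots,\alpha_n$ are the eigenvalues of $x$, put
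$$\Lambda=\{e\in\Z^n\mid \alpha_1^{e_1}\cdots\alpha_n^{e_n}=1\}.$$
The group $G(x_s)$ is conjugate to the group of all $\diag(a_1,\ldots,a_n)$ with
$\prod_ia_i^{e_i}=1$ for every $e\in\Lambda$. It is connected exactly when
$\Z^n/\Lambda$, the group generated by the $\alpha_i$, is torsion free (see
\cite[\S4]{degraaf}). When the $\alpha_i$ are the roots of $P_\p$, in some order,
we denote this diagonal group by $D_\p$. A basis of $\Lambda$ can then be computed
(\cite{ge}). So we have equations over $\Q$ for $D_\p$, and we can decide whether
it is connected.

Set $q=\ell$ if $\ell$ is odd and $q=4$ if $\ell=2$. The three lemmas of this
section are essentially due to Serre (\cite{serre}, see also \cite{lp92,lp97}). We
prove them in the form that we need.

\begin{lemma}\label{lem:conn}
If $x\in\GL(n,\Z_\ell)$ and $x\equiv1\bmod q$, then $G(x)$ is connected.
\end{lemma}

\begin{proof}
The matrix $(x-1)/q$ is integral, so the eigenvalues of $x$ lie in the
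multiplicative group $\{a\in F\mid |a-1|\le|q|\}$. This group is torsion free,
because a root of unity $\zeta\ne1$ has $|\zeta-1|\ge|\ell|^{1/(\ell-1)}>|q|$.
\end{proof}

Let $\ch$ be the map that sends a matrix to its characteristic polynomial. We view
it as a morphism from $\GL(n,F)$ to the variety of monic polynomials of degree $n$
with nonzero constant term. Its restriction to the diagonal matrices is finite. So
it sends a closed set of diagonal matrices to a closed set of the same dimension.
If $T$ is a maximal torus of $G^\circ$ then $\ch(G^\circ)=\ch(T)$, and this set has
dimension $r$.

\begin{lemma}\label{lem:closed}
Let $W$ be a component of $G$. Then $\ch(W)$ is closed, and it contains $\ch(1)$ if
and only if $W=G^\circ$.
\end{lemma}

\begin{proof}
Let $x\in W$. As $x_u\in G^\circ$, we have $x_sG(x_s)^\circ\subset W$. This coset is
conjugate to a component $B$ of a closed group of diagonal matrices, and
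$\ch(x)\in\ch(B)\subset\ch(W)$. Only countably many such $B$ exist. So $W$ is a
countable union of closed sets $W\cap\ch^{-1}(\ch(B))$ with $\ch(B)\subset\ch(W)$.
Since $W$ is irreducible and $F$ is uncountable, one of these sets is $W$. Hence
$\ch(W)=\ch(B)$ is closed. Finally, an element with characteristic polynomial
$\ch(1)$ is unipotent, and so lies in $G^\circ$.
\end{proof}

For $m\ge1$ let $M_m$ be the compositum of all Galois extensions of $K$ of degree
at most $m$ that are unramified outside $S$. The discriminants of these extensions
are explicitly bounded, so by the theorem of Hermite and Minkowski there are
finitely many and they can be listed. Hence $M_m$ is a number field that we can
compute. Every continuous homomorphism from $\Gamma$ to a group of order at most
$m$ factors through $\Gal(M_m/K)$. For each conjugacy class of $\Gal(M_m/K)$, a
search finds a prime outside $S$ with that Frobenius class.

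We put $L=M_m$ for $m=|\GL(n,\Z/q\Z)|$, and $Q=\Gal(L/K)$. By Lemma \ref{lem:conn}
we have $\rho(\Gamma_L)\subset G^\circ$. As $\Gamma_L$ has finite index in $\Gamma$,
the set $\rho(\gamma\Gamma_L)$ is Zariski dense in $\rho(\gamma)G^\circ$ for every
$\gamma\in\Gamma$. For a conjugacy class $C$ of $Q$ let $\Gamma_C$ be its preimage
in $\Gamma$. Then $\rho(\Gamma_C)$ is either contained in $G^\circ$ or disjoint from
it.

\begin{lemma}\label{lem:serre}
Suppose that $\rho(\Gamma_C)\subset G^\circ$. Then there is a prime $\p\notin S$
with Frobenius class $C$ such that $D_\p$ is conjugate to a maximal torus of
$G^\circ$.
\end{lemma}

\begin{proof}
We first show that only finitely many tori occur as $D_\p^\circ$. This torus is
determined by the set of $e\in\Z^n$ for which $\prod_i\alpha_i^{e_i}$ is a root of
unity. By Kronecker's theorem this means that the product has absolute value $1$
at every place. Let $j_i$ be the integer attached to $\alpha_i$, and let $p$ be the
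residue characteristic of $\p$. The archimedean places give the condition
$\sum_ie_ij_i=0$. The algebraic integer $\alpha_i$ divides $(N\p)^{j_i}$, so the
finite places not above $p$ give no condition. A valuation $v$ above $p$, with
$v(p)=1$, gives the condition $\sum_ie_iv(\alpha_i)=0$. Here
$v(\alpha_i)\in\frac1{n!}\Z$ and $0\le v(\alpha_i)\le w[K:\Q]$. So all conditions
are drawn from a finite set of linear equations that does not depend on $\p$.

Let $Y$ be the union of the sets $\ch(D_\p^\circ)$ with $\dim D_\p<r$. It is closed
of dimension less than $r$. Put $m=|Q|$. The $m$-th power map is surjective on a
maximal torus of $G^\circ$, so
$$U=\{x\in G^\circ\mid\ch(x^m)\notin Y\}$$
is a nonempty Zariski open subset of $G^\circ$. Hence $\Gamma_C\cap\rho^{-1}(U)$ is
nonempty and open in $\Gamma$. It therefore contains a Frobenius element $\gamma$ at
some prime $\p$. Write $x=\rho(\gamma)$. Since $\gamma^m\in\Gamma_L$, the group
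$G(x^m)$ is connected, so $\ch(x^m)\in\ch(D_\p^\circ)$. As $x\in U$ we get
$\dim G(x_s)=\dim D_\p\ge r$. But $x_s\in G^\circ$ lies in a maximal torus of
$G^\circ$, and so $G(x_s)$ is equal to that torus.
\end{proof}

\section{Deciding identities}\label{sec:id}

Let $f$ be a polynomial with rational coefficients in $n$ variables. We regard it
as a function of the coefficients of a monic polynomial of degree $n$. Here we
decide whether $f$ vanishes on $\ch(\rho(\Gamma_C))$. Faltings showed that finitely
many Frobenius traces suffice to compare two representations (\cite[proof of Satz
5]{faltings}). We apply his argument to a tensor construction on $\rho$.

\begin{theorem}\label{thm:id}
Given $f$ and a conjugacy class $C$ of $Q$, one can compute a finite set $\Sigma$ of
primes with Frobenius class $C$ such that $f$ vanishes on $\ch(\rho(\Gamma_C))$ if
and only if $f(P_\p)=0$ for all $\p\in\Sigma$.
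\end{theorem}

\begin{proof}
The function $f\circ\ch$ is a polynomial in the entries of a matrix, of degree at
most $e=n\deg f$. Let $\tau$ be the regular representation of $Q$ over $\Z_\ell$,
and put
$$\sigma=\Big(\bigoplus_{i=0}^e\rho^{\otimes i}\Big)\otimes\tau .$$
Let $N$ be its dimension. Define $\varphi(\gamma)=f(\ch(\rho(\gamma)))$ for
$\gamma\in\Gamma_C$, and $\varphi(\gamma)=0$ for all other $\gamma\in\Gamma$. This is
a class function. The characteristic function of $C$ is a linear combination of
matrix entries of $\tau$. Hence $\varphi(\gamma)=\lambda(\sigma(\gamma))$ for a
$\Q_\ell$-linear form $\lambda$ on the $N\times N$-matrices.

Let $R$ be the $\Z_\ell$-span of $\sigma(\Gamma)$. It is a ring, and it is free of
rank at most $N^2$ over $\Z_\ell$. So the homomorphism
$\Gamma\to(R/\ell R)^\times$ factors through $\Gal(M_m/K)$, where $m=\ell^{N^2}$.
Compute a finite set $\Sigma'$ of primes outside $S$ whose Frobenius classes cover
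$\Gal(M_m/K)$. The Frobenius elements at the primes of $\Sigma'$ have the same image
in $R/\ell R$ as $\Gamma$. By Nakayama's lemma their images under $\sigma$ span $R$.
So $\varphi=0$ if and only if $\varphi$ vanishes on these elements. We let $\Sigma$
consist of the primes of $\Sigma'$ whose Frobenius class in $Q$ is $C$.
\end{proof}

The numbers $f(P_\p)$ are rational, so the condition in the theorem can be checked
exactly. This is the only place where we verify an equality that involves all of
$\Gamma$.

\section{Listing and excluding candidates}\label{sec:cand}

For a subgroup $H\subset\GL(n,F)$ let $c(H)$ be the dimension of its commutant, the
algebra of all matrices that commute with $H$. The next lemma is known; it
underlies the rank criterion for the Mumford--Tate conjecture in \cite{lp95}, and
it is also found in \cite{wintenberger}.

\begin{lemma}\label{lem:rigid}
Let $H_1\subset H_2$ be connected reductive subgroups of $\GL(n,F)$ of the same
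rank. If $c(H_1)\le c(H_2)$ then $H_1=H_2$.
\end{lemma}

\begin{proof}
The commutant of $H_2$ is contained in that of $H_1$, so the two are equal. Hence
the centre of $H_1$ is central in $H_2$. Let $\Phi_1\subset\Phi_2$ be the root
systems with respect to a common maximal torus. The centre of $H_1$ is the
intersection of the kernels of the roots in $\Phi_1$. Every $\beta\in\Phi_2$ is
trivial on it, so $\beta=\alpha_1+\cdots+\alpha_k$ with $\alpha_i\in\Phi_1$.

We show that $\beta\in\Phi_1$ by induction on $k$. From $(\beta,\beta)>0$ we get
$(\beta,\alpha_i)>0$ for some $i$. So $\beta=\alpha_i$ or
$\beta-\alpha_i\in\Phi_2$. In the second case $\beta-\alpha_i\in\Phi_1$ by
induction. The root space of $\beta$ is the bracket of those of $\beta-\alpha_i$ and
$\alpha_i$, so it lies in $\Lie(H_1)$. Thus $\Phi_1=\Phi_2$, and the groups have the
same dimension.
\end{proof}

\begin{lemma}\label{lem:list}
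In each of the following cases one can compute a finite list of pairwise
non-conjugate groups, defined over $\Qb$, that represents all conjugacy classes of
the groups described.
\begin{enumerate}
\item[(a)] Given a torus $T$ of diagonal matrices: the connected reductive subgroups
of $\GL(n,F)$ with a maximal torus conjugate to $T$.
\item[(b)] Given a connected reductive $H_0\subset\GL(n,F)$ defined over $\Qb$ and a
finite group $\pi$: the algebraic subgroups with identity component conjugate to
$H_0$ and component group isomorphic to $\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Conjugacy is decidable, so repetitions can be removed at the end.

(a) Let $\mu_1,\ldots,\mu_n$ be the diagonal entries, viewed as characters of $T$.
They generate its character group. Let $H$ be connected and reductive with maximal
torus $T$. A root $\alpha$ of $H$ is one of the differences $\mu_i-\mu_j$. The
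reflection $s_\alpha$ permutes the $\mu_i$, and it determines the coroot by
$s_\alpha(\mu)=\mu-\langle\mu,\alpha^\vee\rangle\alpha$. So there are finitely many
possible root data on the character group of $T$, and we can list them.

For each of these, Weyl's character formula decides whether $\mu_1,\ldots,\mu_n$ are
the weights, with multiplicity, of a representation of the corresponding reductive
group. If so, this representation is unique up to isomorphism. We construct it over
$\Q$ (\cite{gra17}), and obtain equations for its image as the closure of the
product of the torus and the root subgroups. By the isomorphism theorem for
reductive groups, $H$ is conjugate to one of these images.

(b) The normalizer $N$ of $H_0$ is the stabilizer of $\Lie(H_0)$, so we have
equations for it. Consider the variety
$$\mathcal Y=\{(y_a)_{a\in\pi}\in N^\pi\mid y_ay_by_{ab}^{-1}\in H_0
\text{ for all }a,b\in\pi\}.$$
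It maps to the variety of homomorphisms $\pi\to N/H_0$. In characteristic zero
$H^1(\pi,\Lie(N/H_0))=0$, so by Weil's rigidity theorem (\cite{weil}) every orbit of
$N/H_0$ on that variety is open. Hence each irreducible component of $\mathcal Y$
maps into a single orbit. We choose a $\Qb$-point $(y_a)$ on every component and form
the group $\bigcup_ay_aH_0$. We keep it if the cosets $y_aH_0$ are distinct. A group
as in (b) has a conjugate that arises from a point of $\mathcal Y$. Therefore it is
conjugate to one of the groups that we kept.
\end{proof}

To exclude a candidate we use traces of products. For a $k$-tuple $x$ of matrices,
let $t_k(x)$ be the vector of the traces of all nonempty words in $x$ of length less
than $2^n$. We need the following facts.
\begin{itemize}
\item The coordinates of $t_k$ generate the ring of invariants of $k$-tuples of
matrices under simultaneous conjugation. Two tuples that act semisimply on $F^n$ and
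have the same value of $t_k$ are conjugate (\cite{procesi}).
\item For a reductive subgroup $H\subset\GL(n,F)$, the morphism of invariant-theoretic
quotients $H^k/\!/H\to\GL(n,F)^k/\!/\GL(n,F)$ is finite (\cite{vinberg}, see also
\cite{martin}).
\end{itemize}
Let $Z_k(H)$ be the Zariski closure of $t_k(H^k)$. A finite morphism has closed image,
so these facts give
\begin{equation}\label{eq:vin}
Z_k(H)\cap t_k(\GL(n,F)^k)=t_k(H^k).
\end{equation}

Let $E$ be $K$ or $L$, and let $G_E$ be the Zariski closure of $\rho(\Gamma_E)$. So
$G_K=G$ and $G_L=G^\circ$.

\begin{theorem}\label{thm:excl}
There is a procedure that takes a reductive group $H\subset\GL(n,F)$ defined over
$\Qb$, and halts if and only if $G_E$ is not conjugate to a subgroup of $H$.
\end{theorem}

\begin{proof}
We claim that $G_E$ is conjugate to a subgroup of $H$ if and only if
$t_k(x)\in Z_k(H)$ for all $k$ and all $x\in\rho(\Gamma_E)^k$. The condition is clearly
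necessary. Suppose that it holds. A closed subgroup of $\GL(n,\Z_\ell)$ is
topologically finitely generated. So we can choose $x$ such that it generates a
Zariski dense subgroup of $G_E$, and then $x$ acts semisimply. By \eqref{eq:vin} there
is $y\in H^k$ with $t_k(y)=t_k(x)$. The closure of the group generated by $y$ is the
semidirect product of its unipotent radical and a reductive group $H'$
(\cite{mostow}). Let $y'$ be the projection of $y$ to $H'$. The unipotent radical acts
trivially on the composition factors of $F^n$, so $t_k(y')=t_k(y)$. Also $y'$ generates
a dense subgroup of $H'$, so it acts semisimply. Hence $x$ and $y'$ are conjugate, and
$G_E$ is conjugate to $H'\subset H$. This proves the claim.

Now let $j\ge2$ and $m=|\GL(n,\Z/\ell^j\Z)|$, so that $L\subset M_m$. The function
$\tr\,\rho(\gamma)\bmod\ell^j$ is a class function on $\Gal(M_m/K)$. We compute it by
finding a prime for each class and reading off the trace from $P_\p$. So for every
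$k$-tuple in $\Gal(M_m/E)$ we know the corresponding vector $t_k(x)$ modulo $\ell^j$.
We also compute equations for $Z_k(H)$ whose coefficients are algebraic integers. The
procedure runs through all pairs $(k,j)$ and all such tuples. It halts when one of the
equations takes a value that is not divisible by $\ell^j$ in the valuation ring of $F$.
This happens at some point exactly when $t_k(x)\notin Z_k(H)$ for some $k$ and $x$.
\end{proof}

\section{Computing the monodromy group}\label{sec:main}

The input is an admissible representation $\rho$. For the last two steps we also need
an algorithm that prints integers $c_1\le c_2\le\cdots$ which are eventually equal to
$c(G^\circ)$. We do not need to know when that value is reached.

The plan is as follows. Each connected $D_\p$ is conjugate to a subtorus of $G^\circ$,
and so is a lower bound for a maximal torus. Theorem \ref{thm:id} tells us when such a
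bound is sharp. After that only finitely many groups are possible. Theorem
\ref{thm:excl} removes those that do not contain a conjugate of $G^\circ$, and the
commutant removes those that are too large. The steps are these.

\begin{enumerate}
\item Compute $L$ and $Q$. For each conjugacy class $C$ of $Q$ run the following two
searches in parallel, until one of them succeeds.
\begin{enumerate}
\item Look for a prime $\p\notin S$ with Frobenius class $C$ and $D_\p$ connected.
\item Using Theorem \ref{thm:id}, look for a rational polynomial $f$ that vanishes on
$\ch(\rho(\Gamma_C))$ and has $f(\ch(1))\ne0$.
\end{enumerate}
Let $Q_0$ be the union of the classes for which (a) succeeds, and put $\pi=Q/Q_0$.
\item Run through the primes $\p\notin S$ that split completely in $L$. For each one
compute equations over $\Q$ for $\ch(D_\p)$. Decide by Theorem \ref{thm:id} whether they
all vanish on $\ch(\rho(\Gamma_L))$. At the first $\p$ for which they do, put $T=D_\p$.
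\item Compute the list of Lemma \ref{lem:list}(a) for $T$. Run the procedure of Theorem
\ref{thm:excl} with $E=L$ on all its members in parallel, and discard a member when its
procedure halts. At the $i$-th time step also discard every member $H$ with $c(H)<c_i$.
Stop when one member is left, and call it $H_0$.
\item Compute the list of Lemma \ref{lem:list}(b) for $H_0$ and $\pi$. Discard members in
the same way by Theorem \ref{thm:excl}, now with $E=K$ and without using the $c_i$. When
one member is left, output it.
\end{enumerate}

\begin{theorem}\label{thm:main}
Steps (1) and (2) terminate for every admissible $\rho$. The fixed field of $Q_0$ is
$\Kc$, the group $\pi$ is isomorphic to $G/G^\circ$, and $T$ is conjugate to a maximal
torus of $G$. If the sequence $(c_i)$ is supplied, then Steps (3) and (4) terminate and
the output is conjugate to $G$.
\end{theorem}

\begin{proof}
Consider a class $C$ in Step (1). Choose $\gamma\in\Gamma_C$ and put
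$W=\rho(\gamma)G^\circ$. Conjugate components have the same image under $\ch$. So by Lemma
\ref{lem:closed} the closure of $\ch(\rho(\Gamma_C))$ is $\ch(W)$. The polynomials $P_\p$
with Frobenius class $C$ are dense in this set and have rational coefficients. Hence
$\ch(W)$ is defined over $\Q$. By Lemma \ref{lem:closed} again, search (b) succeeds if and
only if $W\ne G^\circ$. If search (a) succeeds, then some $x\in\rho(\Gamma_C)$ has $G(x)$
connected, so $W=G^\circ$. Conversely, if $W=G^\circ$ then (a) succeeds by Lemma
\ref{lem:serre}. So exactly one search succeeds, and $Q_0$ is the kernel of the surjection
$Q\to G/G^\circ$.

In Step (2) each $D_\p$ is connected by Lemma \ref{lem:conn}, so it is conjugate to a
subtorus of $G^\circ$. The test succeeds if and only if $\ch(G^\circ)\subset\ch(D_\p)$. In
that case $r\le\dim D_\p$, so the subtorus is maximal. Conversely the test succeeds if the
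subtorus is maximal. By Lemma \ref{lem:serre} for $C=\{1\}$, this occurs for some $\p$.

The list in Step (3) has exactly one member conjugate to $G^\circ$. That member is never
discarded, because $c_i\le c(G^\circ)$ for all $i$. Let $H$ be any member that is never
discarded. By Theorem \ref{thm:excl} it contains a conjugate $H_1$ of $G^\circ$. Since
$c_i=c(G^\circ)$ for large $i$, we have $c(H_1)\le c(H)$. Both groups have rank $r$, so
$H=H_1$ by Lemma \ref{lem:rigid}. Thus all other members are discarded after finitely many
steps, and $H_0$ is conjugate to $G^\circ$.

In the same way the list in Step (4) has exactly one member conjugate to $G$, and it is
never discarded. Any member that is never discarded contains a conjugate of $G$. It has the
same dimension and the same number of components as $G$, so it equals that conjugate.
\end{proof}

\begin{rmk}
By Remark \ref{rem:var}, the first part of the theorem applies to every cohomology group of
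every smooth projective variety over $K$. If $G^\circ$ acts irreducibly on $F^n$, then the
second part applies as well, with $c_i=1$ for all $i$.
\end{rmk}

\section{Computing the Galois image of an abelian variety}\label{sec:ab}

Now let $A$ be an abelian variety of dimension $g\ge1$ over $K$. Let $\rho$ be the
representation on its Tate module, $n=2g$, and $V=\Q_\ell^n$. We choose bases of the groups
$A[\ell^j]$, one after the other, compatible with multiplication by $\ell$. In these bases we
can compute $\rho$ modulo any power of $\ell$. We use the following results.
\begin{itemize}
\item For every finite extension $E$ of $K$, the Galois group of $E$ acts semisimply on $V$,
with commutant $\End(A_E)\otimes\Q_\ell$ (\cite{faltings}).
\item The group $\rho(\Gamma)$ is open in $G(\Q_\ell)$, and $G$ contains the scalar matrices
(\cite{bogomolov}).
\end{itemize}
In particular $\rho$ is admissible, with $w=1$.

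Let $\chi$ be the $\ell$-adic cyclotomic character. By the Weil pairing of a polarization, $G$
consists of symplectic similitudes, and the multiplier of $\rho(\gamma)$ is $\chi(\gamma)$. So
we may view $\chi$ as a character of $G$. Let $G^1$ be its kernel. The {\em Sato--Tate group}
of $A$, relative to $\ell$ and an embedding $F\to\C$, is a maximal compact subgroup of
$G^1(\C)$ (\cite{fkrs}). The {\em Tate classes} of codimension $j$ on $A^m$ are the
$G^\circ$-invariants in $H^{2j}(A^m_{\overline K},\Q_\ell)(j)$. Those defined over $K$ are the
$G$-invariants.

\begin{theorem}\label{thm:ab}
There is an algorithm that, given $K$, $A$ and $\ell$, computes the following.
\begin{enumerate}
\item[(a)] The field $\Kc$, and equations over $\Qb$ for groups conjugate to $G$ and to $G^1$.
\item[(b)] For any given $m$ and $j$, the dimension of the space of Tate classes of codimension
$j$ on $A^m$, and of the subspace of those defined over $K$.
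\item[(c)] A basis of $\g=\Lie(G)$ over $\Q_\ell$ and a representative in $\rho(\Gamma)$ of every
component of $G$, to any requested precision.
\item[(d)] An integer $k$ and the reduction $I_k$ of $\rho(\Gamma)$ modulo $\ell^k$, such that
$$\rho(\Gamma)=\{x\in G(\Q_\ell)\cap\GL(n,\Z_\ell)\mid x\bmod\ell^k\in I_k\}.$$
\end{enumerate}
\end{theorem}

\begin{proof}
Apply the theorem of Faltings to an extension of $\Kc$ over which all endomorphisms of $A$ are
defined. It shows that $c(G^\circ)$ is the rank of $\End(A_{\overline K})$. We can enumerate the
endomorphisms, by running through the closed subvarieties of $A\times A$ over $\Qb$ and keeping
the graphs of homomorphisms. The tangent space of a graph at the origin gives the action on
$\Lie(A)$, as a matrix with algebraic entries. In characteristic zero this action is faithful.
Let $c_i$ be the dimension of the $\Q$-span of the first $i$ matrices found. This sequence is
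computable, nondecreasing and eventually equal to $c(G^\circ)$. So Theorem \ref{thm:main} gives
$\Kc$ and a conjugate of $G$.

To keep track of $\chi$ we also run the algorithm on the admissible representation
$\rho\oplus\chi$. Its monodromy group is the graph of the character $\chi$ of $G$. A scalar
$t\in G$ acts as $t$ on $V$ and as $t^2$ on the extra line, so we can use the sequence $(c_i+1)$.
We obtain a group $H\subset\GL(n+1,F)$ conjugate to the graph. It has a cocharacter with weights
$1,\ldots,1,2$, and we find one by a search. For any cocharacter of the graph, the weight on the
extra line is a sum of two weights on $V$. So for the one we found, the extra line is the weight
space of weight $2$, and $V\otimes F$ is the weight space of weight $1$. Hence we know both
summands as $H$-modules. This gives $G^1$ and proves (a). It also proves (b), because
$$H^{2j}(A^m_{\overline K},\Q_\ell)(j)=\Big(\bigwedge\nolimits^{2j}(V^*)^{\oplus m}\Big)\otimes\chi^j ,$$
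and the invariants of $H$ and $H^\circ$ in an explicitly given module are found by linear algebra.

Any element of $\rho(\Gamma)$ modulo $\ell^j$ can be lifted, one power of $\ell$ at a time, to an
element of $\rho(\Gamma)$ that we know to any precision. By Lemma \ref{lem:conn} we have
$\Kc\subset K(A[q])$. So lifting one element for each element of $\Gal(\Kc/K)$ gives the
representatives in (c).

Write $M$ for the ring of $n\times n$-matrices over $\Z_\ell$. If $x\in G(\Q_\ell)$ lies in $1+qM$,
then $x^t=\exp(t\log x)\in G$ for all $t\in\Z_\ell$. Hence $\log x\in\g\cap qM$. As $\rho(\Gamma)$
is open in $G(\Q_\ell)$, the logarithms of the elements of $\rho(\Gamma)\cap(1+qM)$ span $\g$. From
(a) we know $d=\dim\g$. We search for $x_1,\ldots,x_d$ in this group such that the $d\times n^2$
matrix of the entries of the $X_i=\log x_i$ has a nonzero $d\times d$ minor. That is an open
condition and is visible at finite precision. So the search ends, and it also gives the valuation
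$v$ of the minor. The $X_i$ form a basis of $\g$, which proves (c).

For (d) we put $k=2v+2$ and compute $I_k$ from $A[\ell^k]$. It suffices to show that
$G(\Q_\ell)\cap(1+\ell^kM)\subset\rho(\Gamma)$. Let $x\in G(\Q_\ell)\cap(1+\ell^jM)$ with $j\ge k$.
Then $\log x\in\g\cap\ell^jM$, and $x\equiv1+\log x\bmod\ell^{j+1}$ because $j\ge2$. By Cramer's rule
$\log x=\sum_it_iX_i$ with $t_i\in\ell^{j-v}\Z_\ell$. The element $y=x_1^{t_1}\cdots x_d^{t_d}$ lies in
$\rho(\Gamma)$. Since $X_i\in qM$, we have
$$y=\prod_i\exp(t_iX_i)\equiv1+\sum_it_iX_i \pmod{\ell^{2(j-v)}} .$$
As $2(j-v)\ge j+1$, it follows that $xy^{-1}\in G(\Q_\ell)\cap(1+\ell^{j+1}M)$. Repeating this shows
that $x$ is a limit of elements of the closed group $\rho(\Gamma)$.
\end{proof}

\section{Examples and practical remarks}

The first case in which the endomorphisms do not determine $G^\circ$ is that of fourfolds. Let $g=4$
and $\End(A_{\overline K})=\Z$. By \cite{mz} there are two possibilities. Either $G^\circ$ is the group
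of all symplectic similitudes, of rank $5$. Or it is, over $F$, the image of
$\GL(1)\times\mathrm{SL}(2)^3$ on the tensor product of the standard representations, of rank $4$. The
first case is confirmed by a single prime with $\dim D_\p=5$. In the second case every prime has
$\dim D_\p\le4$, and checking this for many primes does not by itself prove anything. Step (2) produces
a finite set of primes for which the check is a proof. It does so without constructing any algebraic
cycle or Hodge class.

Three small groups show why the other steps have the form they do.
\begin{itemize}
\item Embed $\mathrm{O}(2)$ in $\SO(3)$. Every element of the non-identity component has eigenvalues
$1,-1,-1$, and so does an element of the identity component. So membership in $G^\circ$ cannot be read
off from one characteristic polynomial. This is why Step (1) has two searches.
\item For $m\ge2$ the subgroups $\SO(2m)$ and $\mathrm{Sp}(2m)$ of $\GL(2m,F)$ have conjugate maximal
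tori, and both act irreducibly. So the torus and the commutant do not determine the group. These two are
separated by Theorem \ref{thm:excl}.
\item The groups $\SO(2m)\subset\SO(2m+1)$ have a common maximal torus. If $G^\circ$ is the smaller one,
then Theorem \ref{thm:excl} never discards the larger one, and only the commutant does. This is the
obstacle that keeps us from computing the whole group for arbitrary varieties.
\end{itemize}

We have not implemented the algorithm, and we make no claim about its running time. The fields $M_m$ in
Theorem \ref{thm:id} are far too large to be constructed in practice, so the result is one of
computability. We also stress that the group we compute is the $\ell$-adic one. Our arguments say nothing
about its equality with the Mumford--Tate group.

\end{document}
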